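\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\bra}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The exponent of the self-repelling Brownian polymer]{The exponent $2/3$ for the self-repelling Brownian polymer via projected Dirichlet forms}
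\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-dimensional self-repelling Brownian polymer with a smooth short-range interaction, in its stationary regime. Its mean square displacement is conjectured to grow like $t^{4/3}$, and the known bounds are $t^{5/4}$ and $t^{3/2}$. We prove the conjectured growth up to logarithmic factors, at every large time, together with the corresponding almost sure statement. The proof restricts the non-symmetric Dirichlet form of the polymer to functions which are constant along the local motions of the environment. On these functions the polymer can be compared with a lattice walk which has a Ray--Knight description.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to determine the displacement exponent of the self-repelling Brownian polymer on the line. We do so by projecting its Dirichlet form onto a lattice model which can be solved.
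\medskip

The polymer is the solution of
\begin{equation}\label{eq:polymer}
\dd X_t=\dd B_t-\Big(\xi(X_t)+\int_0^tb'(X_t-X_s)\,\dd s\Big)\dd t,\qquad X_0=0,
\end{equation}
where $b$ is a smooth positive definite function of short range with $\int b>0$. The particle is pushed down the gradient of its own occupation measure, smoothed by $b$. Such models were introduced by Norris, Rogers and Williams \cite{NRW} and by Durrett and Rogers \cite{DR}. They are continuous versions of the true self-avoiding walk of Amit, Parisi and Peliti \cite{APP}. The initial field $\xi$ is centered Gaussian with covariance $b$ and is independent of $B$. Tarr\`es, T\'oth and Valk\'o \cite{TTV} showed that, with this choice, the environment seen from the particle is stationary.

The exponent can be guessed as follows. On large scales, a primitive of the drift field looks like a Brownian path, both at time $0$ and at time $t$. The difference of these two paths is the smoothed occupation density. If the particle has explored a region of size $R$, the difference should be of order $R^{1/2}$ there. Its total mass is of order $t$, so $R\approx t^{2/3}$.

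This exponent is known for some lattice walks, by work of T\'oth \cite{Toth} and of T\'oth and Vet\H{o} \cite{TV}. The scaling limit was constructed by T\'oth and Werner \cite{TW}, and the polymer is conjectured to scale in the same way (see \cite{TW,TTV,TothICM}). The lattice results rest on Ray--Knight theorems, which require the motion across an edge to depend on that edge only. This fails for a smooth kernel $b$. For Equation \eqref{eq:polymer}, the best result we know is that of \cite{TTV}: in the sense of Laplace transforms,
\[
c\,t^{5/4}\le\E[X_t^2]\le C\,t^{3/2}.
\]
For higher dimensions, where the behavior is different, we refer to \cite{TVa,HTV}.
\medskip

We close the gap between these exponents. We prove that, for all large $t$,
\[
t^{4/3}(\log t)^{-C}\le\E[X_t^2]\le t^{4/3}(\log t)^{C}
\]
(Theorems \ref{th:main} and \ref{th:general}). After averaging in time, the lower bound holds without logarithm. We also show that $\max_{s\le t}|X_s|=t^{2/3+o(1)}$ almost surely. We do not remove the logarithm from the upper bound, we do not identify the scaling limit, and we do not treat the non-stationary start $\xi=0$.

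One step of the proof parallels an idea of Barret and von Renesse \cite{BvR}. They consider a Dirichlet form with a large antisymmetric part, and evaluate it on functions pulled back from the space of orbits of the fast motion. On such functions the large term vanishes identically. In our problem the symmetric part of the form controls only the derivative in the position of the particle. The uncontrolled term is the derivative along the deposit made by the particle in its environment. We therefore use functions which are constant along the deposits made near the current position.

The plan of carrying an exponent from a solvable model to other models through resolvents was used for exclusion processes by Quastel and Valk\'o \cite{QV}, building on Sethuraman \cite{Seth}. It relies there on a sector condition, which is not available here. We replace that condition by the projection and by a local corrector. The corrector is in the spirit of the constructions of hypocoercivity \cite{DMS,AAMN,CLW}.
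\medskip

Let us describe the argument more precisely. The lower bound is a short consequence of stationarity. The upper bound has three steps.
\begin{enumerate}
\item We extract from the Gaussian environment independent variables $(z_j)_{j\in\Z}$. They are chosen so that a deposit modifies finitely many of them and preserves their sum.
\item We let a T\'oth--Vet\H{o} walk run in the environment $(z_j)$. Its mean position at an exponential time of mean $t$ is an almost harmonic function, whose gradient has size $t^{1/6}$.
\item We average this function over the local orbits and pull it back. The result is almost harmonic for the polymer. The main errors are derivatives of terms of size $t^{1/6}$, and they contribute $t^{1/2}\cdot t^{1/6}$ to the displacement.
\end{enumerate}

In Section \ref{sec:setting} we give the assumptions, the Dirichlet form and the orbit space. Section \ref{sec:lattice} deals with the lattice walk. In Section \ref{sec:exponent} we obtain the exponent for compactly supported interactions. Section \ref{sec:general} extends the result to interactions with exponential tails, such as the Gaussian kernel.

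\section{The polymer and its environment}\label{sec:setting}

\subsection{Properties of the process}

\begin{assumption}\label{ass}
We have $b(x)=\int\rho(y)\rho(y+x)\,\dd y$, where $\rho$ is real and smooth, $\int\rho>0$, and $\rho$ and each of its derivatives decay exponentially.
\end{assumption}

\begin{remark}
Gaussian kernels satisfy these assumptions. So does every real positive definite $b\in C_c^\infty(\R)$ with $\int b>0$. In that case $\rho$ can be taken compactly supported, by the Boas--Kac--Krein factorization (see \cite{EGR}).
\end{remark}

Let $W$ be a white noise on $\R$, with law $P$. We set
\[
k_x=\rho(\cdot-x),\qquad m_x=\rho'(\cdot-x)=-\del_xk_x,\qquad \xi(x)=W(k_x).
\]
The field $\xi$ has covariance $b$, and $\bra{m_y,k_x}=b'(x-y)$. For $\e>0$ we consider the process $Z_t=(X_t,W_t)$ given by
\begin{equation}\label{eq:system}
\dd X_t=\sqrt{2\e}\,\dd B_t-\xi_t(X_t)\,\dd t,\qquad W_t=W_0+\int_0^tm_{X_s}\,\dd s,
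\end{equation}
where $\xi_t(x)=W_t(k_x)$. Equation \eqref{eq:polymer} is the case $\e=1/2$. Given $W_0$, the drift is locally Lipschitz with at most linear growth. Hence there is a unique global solution, and Girsanov's formula applies.

The following symmetry is due to \cite{TTV}. We prove it in the form we need.

\begin{lemma}\label{lem:reversal}
Let $Z_0$ be distributed according to the measure $\dd x\otimes P$. Then the paths $(X_s,W_s)_{s\le t}$ and $(X_{t-s},-W_{t-s})_{s\le t}$ have the same distribution. In particular $\dd x\otimes P$ is invariant.
\end{lemma}

\begin{proof}
Take as reference measure the one under which $X$ is a Brownian motion of variance $2\e$ started from $\dd x$, and $W_0$ is an independent white noise. In Stratonovich form, the Girsanov density is
\begin{equation}\label{eq:girsanov}
\exp\Big(-\frac1{2\e}\int_0^t\xi_s(X_s)\circ\dd X_s+\frac12\int_0^t\xi_s'(X_s)\,\dd s-\frac1{4\e}\int_0^t\xi_s(X_s)^2\,\dd s\Big).
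\end{equation}
For a fixed path $X$, we change variables from $W_0$ to $W_t=W_0+M$, where $M=\int_0^tm_{X_s}\dd s$. The Cameron--Martin factor is the exponential of
\[
W_t(M)-\tfrac12\norm{M}_2^2=\int_0^tW_s(m_{X_s})\,\dd s=-\int_0^t\xi_s'(X_s)\,\dd s.
\]
It reverses the sign of the middle term in \eqref{eq:girsanov}. The result is exactly \eqref{eq:girsanov} evaluated on the path $(X_{t-s},-W_{t-s})$, which again satisfies the second equation of \eqref{eq:system}. The reference measure is invariant under time reversal of $X$ and under a change of sign of the white noise.
\end{proof}

Let $\tau$ be the unit shift, $(\tau W)(h)=W(h(\cdot-1))$. We write $g_j=g\circ\tau^j$ for a random variable $g=g(W)$, and $\psi_j=\psi(\cdot-j)$ for a function $\psi$ on $\R$. A function $f(x,W)$ is called \emph{periodic} if $f(x+1,W)=f(x,\tau W)$. For periodic functions we put
\[
\bra{f,g}=\int_0^1\E[fg]\,\dd x,\qquad\norm{f}^2=\bra{f,f}.
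\]
The $L^p$ norm of a random variable is written $\norm{\cdot}_p$. If $a(x,W)$ has compact support in $x$, then
\[
a^\sharp(x,W)=\sum_{j\in\Z}a(x-j,\tau^jW)
\]
is periodic. Moreover $\norm{a^\sharp}^2\le C\int\norm{a(x)}_2^2\,\dd x$, where $C$ depends only on the support. We denote by $\cC$ the linear span of the functions $(\psi\otimes g)^\sharp$, where $\psi\in C_c^\infty(\R)$ and $g$ is a polynomial in finitely many variables $W(h)$, with $h$ in the Schwartz class.

The law of $(X_s-X_0)_s$ does not depend on $X_0$. When we work with periodic functions, we take $X_0$ uniform on $[0,1)$. Lemma \ref{lem:reversal} then remains true for path functionals which are invariant under integer shifts. To see this, split according to $\lfloor X_t\rfloor=j$, shift by $-j$, and sum over $j$. It follows that $\norm{f(Z_s)}_2=\norm f$ for periodic $f$, that $\xi_s(X_s+\cdot)$ has the law of $\xi$, and that $X$ has stationary increments. In particular
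\begin{equation}\label{eq:crude}
\Big\lVert\max_{r\le s}|X_r-X_0|\Big\rVert_p\le C_p(1+s).
\end{equation}

Let $D_h$ be the derivative in $W$ along $h\in L^2(\R)$, so that $\E[D_hg]=\E[W(h)g]$. On $\cC$, the generator of $Z$ is
\[
Lf=\e\,\del_x^2f-\xi(x)\,\del_xf+D_{m_x}f.
\]
We call the last term the \emph{deposit term}. Since $\del_x(D_{k_x}f)=D_{k_x}\del_xf-D_{m_x}f$, integration by parts gives the Dirichlet form $\cE(f,g)=-\bra{Lf,g}=\cE^s(f,g)+\cE^a(f,g)$, with
\[
\cE^s(f,g)=\e\bra{\del_xf,\del_xg},\qquad
\cE^a(f,g)=\bra{\del_xf,D_{k_x}g}-\bra{\del_xg,D_{k_x}f}.
\]
The symmetric part does not control any derivative in $W$. What it does control is given by the next lemma, whose second estimate is the forward--backward martingale bound of Lyons and Zheng \cite{LZ}. For a periodic function $h$ we set
\[
[h]_t=\Big\lVert\int_0^th(Z_s)\,\dd s\Big\rVert_2 .
\]

\begin{lemma}\label{lem:three}
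Let $h$ and $J$ be periodic, with $h$, $J$ and $\del_xJ$ square integrable, and let $f\in\cC$. Then
\[
[h]_t\le t\norm h,\qquad[\del_xJ]_t\le\sqrt{2t/\e}\,\norm J,\qquad[Lf]_t\le2\norm f+\sqrt{2\e t}\,\norm{\del_xf}.
\]
\end{lemma}

\begin{proof}
The first bound follows from stationarity, and the third from It\^o's formula. For the second we may assume by density that $J\in\cC$. Let $\hat X_s=X_{t-s}$. Computing the quadratic covariation of $J(Z)$ and $X$ by Riemann sums, we get
\[
2\e\int_0^t\del_xJ(Z_s)\,\dd s=-\int_0^tJ(Z_s)\,\dd X_s-\int_0^tJ(Z_{t-s})\,\dd\hat X_s .
\]
By Lemma \ref{lem:reversal}, $\hat X$ has drift $+\xi_{t-s}(X_{t-s})$ in the reversed filtration. The two drift contributions therefore cancel. Two martingale terms remain, each of norm $\sqrt{2\e t}\,\norm J$.
\end{proof}

\subsection{Orbit space}\label{sec:orbit}

We first rescale. Let $X$ solve Equation \eqref{eq:polymer} and let $I=\int\rho$. For $\ell\ge1$, the process $\ell^{-1}X_{\ell^{3/2}s/I}$ solves Equation \eqref{eq:system} with the data
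\begin{equation}\label{eq:scaling}
\rho^{(\ell)}(y)=\ell\rho(\ell y)/I,\qquad\e^{(\ell)}=1/(2I\sqrt\ell).
\end{equation}
On large scales the antisymmetric part is thus dominant, as in \cite{BvR}.

\begin{definition}
The pair $(\rho,\e)$ is \emph{$(A,\ell)$-normalized} if $\rho$ is supported in $[-\frac1{50},\frac1{50}]$ and
\[
\int\rho=1,\qquad\int|y\rho(y)|\,\dd y\le\frac A\ell,\qquad\int\rho^2\le A\ell,\qquad\frac1{A\sqrt\ell}\le\e\le1 .
\]
\end{definition}

From here to the end of Section \ref{sec:upper}, we work with $(A,\ell)$-normalized data, with $\ell\ge\ell_0(A)$ large. The constants $c$ and $C$ depend only on $A$.

\begin{lemma}\label{lem:basis}
There is a smooth function $\eta$, supported in $[-\frac34,\frac98]$, such that $|\eta|\le C$, $\int\eta=1$, $\sum_j\eta_j=1$, and the functions
\[
e_j=\rho*\eta_j=\int\eta_j(x)\,k_x\,\dd x,\qquad j\in\Z,
\]
are orthonormal in $L^2(\R)$. Moreover $\sum_je_j=1$.
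\end{lemma}

\begin{proof}
Fix a smooth $\theta\ge0$, supported in $[-\frac34,\frac34]$, with $\sum_j\theta_j=1$. Then $\theta=1$ on $[-\frac14,\frac14]$. Fix also a smooth $\psi\ne0$, supported in $[-\frac18,\frac18]$, with $\int\psi=0$. As $\ell\to\infty$, $\rho*\theta\to\theta$ and $\rho*\psi\to\psi$ in $L^2$. Hence, for large $\ell$, the numbers $\gamma=\bra{\rho*\theta,\rho*\theta_1}$ and $n=\norm{\rho*\psi}_2$ lie between two positive constants. We set
\[
\eta=\theta+\sqrt\gamma\,(\psi-\psi_1)/n .
\]
The function $\rho*\theta$ overlaps only its two nearest translates, and $\sum_j\rho*\theta_j=1$. Thus $\norm{\rho*\theta}_2^2=1-2\gamma$. The functions $\rho*\psi_j$ have disjoint supports and zero integral, and each $\rho*\theta_i$ is constant on each of these supports. So they are orthogonal to each other and to all the $\rho*\theta_i$. We obtain $\norm{e_0}_2^2=1-2\gamma+2\gamma=1$, $\bra{e_0,e_1}=\gamma-\gamma=0$, and $\bra{e_0,e_j}=0$ for $j\ge2$. The other properties are clear.
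\end{proof}

The variables
\begin{equation}\label{eq:z}
z_j=W(e_j)=\int\eta_j(x)\,\xi(x)\,\dd x
\end{equation}
are independent standard Gaussians. We define
\[
d_j=e_{j-1}-e_j,\qquad d=d_0,\qquad U=\mathrm{span}(d_{-2},\dots,d_3).
\]
Moving $W$ along $d_j$ increases $z_{j-1}$ and decreases $z_j$, at unit speed.

For a finite dimensional space $V\subset L^2(\R)$, let $\Pi_V$ be the conditional expectation given $(W(h))_{h\perp V}$. We write $\Pi_h$ when $V=\R h$. Our orbits are the affine spaces $z+U$, and $\Pi_U$ is the projection onto the functions which are constant on them. If $g$ is a function of $z$, then $\Pi_Ug$ is a function of
\begin{equation}\label{eq:integrals}
(z_i)_{|i|\ge4}\qquad\text{and}\qquad z_{-3}+\dots+z_3 .
\end{equation}

\begin{lemma}\label{lem:poincare}
For $g\in L^2(P)$ we have $\norm{g-\Pi_Ug}_2\le C\sum_{i=-2}^3\norm{g-\Pi_{d_i}g}_2$.
\end{lemma}

\begin{proof}
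On the $n$-th Wiener chaos, $\Pi_{d_i}$ acts as $R_i^{\otimes n}$, where $R_i$ is the orthogonal projection on $d_i^\perp$. The product $R_{-2}\cdots R_3$ is the identity on $U^\perp$ and preserves $U$. Its norm on $U$ is an absolute constant $a<1$, because a vector whose length is preserved is orthogonal to every $d_i$. Hence $S=\Pi_{d_{-2}}\cdots\Pi_{d_3}$ fixes the range of $\Pi_U$ and has norm at most $a$ on its orthogonal complement. Therefore
\[
(1-a)\norm{g-\Pi_Ug}_2\le\norm{g-Sg}_2\le\sum_i\norm{g-\Pi_{d_i}g}_2 .\qedhere
\]
\end{proof}

We can now state the main property of the projection: the deposit term vanishes on pulled-back functions, and no regularity in $W$ is needed. Let $\Theta(x)=\int_x^{x+1}\eta$. This function is supported in $[-\frac74,\frac98]$.

\begin{proposition}\label{prop:pullback}
Let $g\in L^4(P)$ be a function of $z$ such that $\Pi_Ug=g$, and let $f=x+(\Theta\otimes g)^\sharp$. Then $\del_xf=\big(\eta\otimes(1+g_1-g)\big)^\sharp$, and
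\[
f(Z_t)-f(Z_0)=\int_0^t\big(\e\,\del_x^2f-\xi\,\del_xf\big)(Z_s)\,\dd s+\sqrt{2\e}\int_0^t\del_xf(Z_s)\,\dd B_s .
\]
\end{proposition}

\begin{proof}
The first formula follows from $\Theta'=\eta_{-1}-\eta$ and $\sum_j\eta_j=1$. Let $x$ be in the support of $\Theta$. Then $\bra{m_x,e_i}=0$ for $|i|\ge4$, by comparison of the supports. Hence $\sum_{|i|\le3}\bra{m_x,e_i}=\int m_x=0$. So $D_{m_x}$ annihilates all the variables \eqref{eq:integrals}. If $g$ is a polynomial in these variables, the second formula is therefore It\^o's formula. Such polynomials approximate $g$ in $L^4$, and every term passes to the limit in $L^2$ by stationarity.
\end{proof}

\section{The lattice process}\label{sec:lattice}

We consider a walk $Y$ on $\Z$ in an evolving environment $z\in\R^\Z$. While $Y=j$, the environment moves along $d_j$. The walk jumps to $j+1$ at rate $1+z_j^-$ and to $j-1$ at rate $1+z_{j-1}^+$, where $z^\pm=\max(\pm z,0)$. Its generator acts on families $u=(u_j(z))_{j\in\Z}$ by
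\[
(\cL u)_j=D_{d_j}u_j+(1+z_j^-)(u_{j+1}-u_j)+(1+z_{j-1}^+)(u_{j-1}-u_j).
\]
This is one of the walks of \cite{TV}. We start it from $Y_0=0$, in an environment of independent standard Gaussians.

\subsection{Displacement}

We need a tail bound for this initial condition. We derive it from the decomposition into independent edges found in \cite{TV}.

\begin{proposition}\label{prop:lattice}
The walk does not explode. For $t$ large and every integer $R\ge1$,
\[
\PP\Big(\max_{s\le t}|Y_s|\ge R\Big)\le C\exp(-cRt^{-2/3}).
\]
\end{proposition}

\begin{proof}
We attach to each edge $(j,j+1)$ an independent process with two modes. In the left mode its value $z$ decreases at unit speed, and it switches at rate $1+z^-$. In the right mode its value increases at unit speed, and it switches at rate $1+z^+$. It starts from $z_j$, in the left mode if $j\ge0$ and in the right mode otherwise. The walk is obtained as follows. While $Y=j$, we run the processes of the two adjacent edges and freeze the others. The walk crosses the first of these two edges that switches.

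Let $H_R$ be the hitting time of $R$, and let $\Lambda_j$ be the time spent at $j$ before $H_R$. For $j\ge0$, let $n_j(s)$ be the time that the edge $(j,j+1)$ has spent in the left mode when its time in the right mode first exceeds $s$. At time $H_R$, the edges between $0$ and $R$ are in the right mode. Hence, on $\{H_R<\infty\}$,
\[
\Lambda_R=0,\qquad\Lambda_j=n_j(\Lambda_{j+1})\quad(0\le j<R),\qquad H_R\ge\sum_{j=0}^R\Lambda_j .
\]
We use this recursion to define the $\Lambda_j$ in all cases. The $n_j$ are independent copies of a process $n$, so $\Lambda_R,\Lambda_{R-1},\dots$ is a Markov chain on $\R_+$. Its increment from the state $s$ is $\Delta=n(s)-s$. We claim that, uniformly in $s\ge0$,
\begin{equation}\label{eq:increments}
\E[\Delta]\ge0,\qquad\E[|\Delta|^3]\le C,\qquad\E[\Delta^2]\ge c .
\end{equation}

Let $z$ be the initial value of the edge, and let $\omega(s)=z-\Delta$ be its value read on the clock of the right mode. Let $G$ be a primitive of $1+x^-$. The Markov process $\omega$ increases at unit speed. For $y\le x$, it jumps from $x$ to $(-\infty,y]$ at rate $(1+x^+)e^{G(y)-G(x)}$. The standard Gaussian density $\nu$ satisfies
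\begin{equation}\label{eq:balance}
(\nu e^{-G})'(x)=-(1+x^+)\,\nu(x)e^{-G(x)}.
\end{equation}
Integrating over $[y,\infty)$ shows that the upward and downward fluxes through each level $y$ are equal. So $\nu$ is invariant for $\omega$.

We can construct $\omega$ from a Poisson process of unit intensity on $\R_+^2$. At a point $(s,r)$, we replace $x$ by $\min(x,y)$, where
\[
G(y)=\log r+G(x)-\log(1+x^+).
\]
This map is nondecreasing in $x$, so the construction preserves order. Since $\omega(0)\le z$, the process $\omega$ stays below the stationary copy started from $z$. This proves $\E[\Delta]\ge0$.

By \eqref{eq:balance}, the density of $\omega(0)$ is
\[
(1+y^-)e^{G(y)}\int_y^\infty\nu e^{-G}\le(1+y^-)\,\nu(y).
\]
The invariance of $\nu$ and the Cauchy--Schwarz inequality then bound all the moments of $\omega(s)$, uniformly in $s$. This gives the second claim.

If $s\le1$, then $\Delta\ge n(0)-1$ and $\PP(n(0)\ge2)>0$. If $s>1$, then $|\omega(s-1)|\le C$ with probability at least $\frac12$. On this event, and given the past, each of the following has probability at least $c$: there is no jump in $(s-1,s]$, or there is a jump of size at least $2$. The corresponding values of $\omega(s)$ differ by at least $2$. This completes the proof of \eqref{eq:increments}.

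Now let $\Psi(y)=1+e^{-y^2}$, $\psi(s)=\Psi(t^{-1/3}s)$ and $y=t^{-1/3}s$. Since $\Psi'\le0$ on $\R_+$, Taylor's formula and \eqref{eq:increments} give
\[
\E[\psi(s+\Delta)]\le\psi(s)+\tfrac12t^{-2/3}\Psi''(y)\,\E[\Delta^2]+Ct^{-1}.
\]
For large $t$, the right-hand side is at most $(1-ct^{-2/3})\psi(s)$ if $y\le\frac12$, and at most $(1+Ct^{-2/3})\psi(s)$ in all cases. If $y>\frac12$, then $s/t\ge\frac12t^{-2/3}$. Hence there is a constant $C_0$ such that
\[
e^{-C_0s/t}\,\E[\psi(s+\Delta)]\le e^{-ct^{-2/3}}\psi(s)\qquad\text{for all }s\ge0 .
\]
We iterate this inequality $R$ times and use $1\le\psi\le2$. We obtain
\[
\PP(H_R\le t)\le e^{C_0}\,\E\big[e^{-C_0\sum_{j=1}^R\Lambda_j/t}\big]\le2e^{C_0}e^{-cRt^{-2/3}}.
\]
The same holds for $-R$, by symmetry. The jump rates stay bounded as long as the time and the range of the walk do, so there is no explosion.
\end{proof}

\subsection{Projected resolvent}

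Let $t$ be large and assume $\ell\le(\log t)^3$. The letter $K$ denotes a quantity of the form $(\log t)^C$, which may change from line to line. Let $N_0$ be a centered Gaussian variable with variance at most $K$. By splitting according to whether $|N_0|$ exceeds $\log t$ standard deviations, we get, for any random variable $g$,
\begin{equation}\label{eq:weight}
\norm{N_0g}_2\le K\norm g_2+t^{-3}\norm g_4 .
\end{equation}

\begin{definition}
A random variable $g$ is \emph{small} if $\norm g_2\le Kt^{1/6}$ and $\norm g_p\le C_pKt$ for every $p<\infty$.
\end{definition}

Smallness is preserved by sums and by shifts. By \eqref{eq:weight}, it is also preserved under multiplication by $N_0$ or by $N_0^\pm$.

Let $T$ be an independent exponential time of mean $t$. We set
\[
\chi(z)=\E[Y_T\mid z],\qquad\bar\chi=\Pi_U\chi,\qquad\bar q=1+\bar\chi_1-\bar\chi ,
\]
where $z$ is the initial environment. Through \eqref{eq:z}, we regard these as functions of $W$.

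\begin{proposition}\label{prop:resolvent}
We have $\norm\chi_p\le C_pt^{2/3}$ for every $p<\infty$, and $\bar q$ is small. Moreover, there are small variables $g$ and $h$ such that $\Pi_dg=0$ and
\begin{equation}\label{eq:projected}
-z_0\,\bar q=g+(h_1-h)+\chi/t .
\end{equation}
\end{proposition}

\begin{proof}
Proposition \ref{prop:lattice} gives $\norm\chi_p\le\norm{Y_T}_p\le C_pt^{2/3}$.

The mean of $Y_T$ for the walk started from $j$ is $u_j=j+\chi_j$. Let $q=u_1-u_0$. Decomposing at the first jump shows that $u_j$ is absolutely continuous on almost every line of direction $d_j$, and that $(\cL u)_j=(u_j-j)/t$. For $j=0$ this reads
\begin{equation}\label{eq:resolvent}
D_d\chi+(1+z_0^-)\,q-(1+z_{-1}^+)\,q_{-1}=\chi/t .
\end{equation}
In the same way, the second moment $S_j$ of $Y_T$ satisfies $(\cL S)_j=(S_j-j^2)/t$. The conditional variances $V_j=S_j-u_j^2$ are the shifts of $V_0$, and they satisfy
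\[
(\cL V)_0=\frac{V_0-\chi^2}t-(1+z_0^-)\,q^2-(1+z_{-1}^+)\,q_{-1}^2 .
\]
All the terms have moments of every order. By Gaussian integration by parts and shift invariance,
\[
\E[D_dV_0]=\E[(z_{-1}-z_0)V_0]=\E[z_0(V_1-V_0)].
\]
The jump terms of $(\cL V)_0$ have expectation $\E[(z_0^--z_0^+)(V_1-V_0)]$. So $\E[(\cL V)_0]=0$, and
\[
2\,\E[q^2]\le\E[Y_T^2]/t\le Ct^{1/3}.
\]
Thus $q$ is small. By \eqref{eq:resolvent}, $D_d\chi$ is small too.

Let $r=\chi-\bar\chi=u_0-\Pi_Uu_0$. For $-2\le i\le3$, the one-dimensional Gaussian Poincar\'e inequality gives
\[
\norm{u_0-\Pi_{d_i}u_0}_2\le\norm{u_0-u_i}_2+\norm{D_{d_i}u_i}_2\le3\norm q_2+\norm{D_d\chi}_2 .
\]
By Lemma \ref{lem:poincare}, $r$ is small. Hence $\bar q=q-(r_1-r)$ is small.

Since $d\in U$, we have $D_dr=D_d\chi$. We define
\[
g=(z_{-1}-z_0)\,r-D_dr,\qquad h=z_{-1}\,r-(1+z_{-1}^+)\,q_{-1}.
\]
Both variables are small. As $W(d)=z_{-1}-z_0$, integration by parts along $d$ gives $\Pi_dg=0$. Equation \eqref{eq:resolvent} becomes
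\[
h-z_0r+(1+z_0^-)\,q-g=\chi/t .
\]
Finally, $h_1-z_0r+(1+z_0^-)q=z_0(r_1-r)-z_0q=-z_0\bar q$. Subtracting these two identities gives \eqref{eq:projected}.
\end{proof}

\section{Identification of the exponent}\label{sec:exponent}

We can now state the main result.

\begin{theorem}\label{th:main}
Let $X$ solve Equation \eqref{eq:polymer} under Assumptions \ref{ass}, with $\rho$ compactly supported. There are constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item For all large $t$,
\[
t^{4/3}(\log t)^{-C}\le\E[X_t^2]\le t^{4/3}(\log t)^C .
\]
\item For all large $t$, we have $\frac1t\int_0^t\E[X_s^2]\,\dd s\ge c\,t^{4/3}$.
\item Almost surely, for all large $t$,
\[
t^{2/3}(\log t)^{-1}\le\max_{s\le t}|X_s|\le t^{2/3}(\log t)^C .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
There is no condition on the strength of the interaction, and $b$ need be neither nonnegative nor monotone on $\R_+$. By Fubini's theorem, the third statement holds for almost every fixed initial field $\xi$.
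\end{remark}

We first treat the term $g$ of Equation \eqref{eq:projected}. We then prove the upper bound, and finally the remaining statements.

\subsection{Local corrector}

We keep the normalized data and the notation of Section \ref{sec:lattice}. Fix a smooth even probability density $w$, supported in $[-3,3]$, which is positive and nonincreasing on $[0,3)$. The next lemma shows that a local observable with zero mean along $d$ has diffusive time integrals, although the noise does not act on $W$.

\begin{lemma}\label{lem:corrector}
If $g\in L^4(P)$ and $\Pi_dg=0$, then
\[
[(w\otimes g)^\sharp]_t\le K\sqrt t\,\big(\norm g_2+t^{-2}\norm g_4\big).
\]
\end{lemma}

\begin{proof}
Let $\bar k=\int w(y)k_y\,\dd y$ and $\kappa_y=k_y-\bar k$. For $x\in\R\cup\{+\infty\}$ and a polynomial $\varphi$, we set
\[
Q_x=\int_{-\infty}^xw(y)\,\kappa_y\otimes\kappa_y\,\dd y,\qquad
N_x\varphi=\int_{-\infty}^xw(y)\big(W(\kappa_y)-D_{\kappa_y}\big)D_{\kappa_y}\varphi\,\dd y .
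\]
We write $Q=Q_\infty$ and $N=N_\infty$, and
\[
\Gamma(\varphi)=\bra{D\varphi,QD\varphi}=\int w(y)(D_{\kappa_y}\varphi)^2\,\dd y .
\]
Then $0\le Q_x\le Q$, and $Q$ has norm at most $K$. The operator $N$ is the Ornstein--Uhlenbeck operator associated with $Q$. It is symmetric, it preserves each chaos and is bounded there, and $\E[\varphi N\varphi]=\E[\Gamma(\varphi)]$.

The variable $N_x\varphi$ is the Gaussian divergence of $Q_xD\varphi$. The divergence of a field $v$ has second moment $\E[|v|^2]+\E[\mathrm{Tr}(Dv\,Dv)]$ (see \cite[Section 1.3]{Nualart}). Hence
\[
\norm{N_x\varphi}_2^2=\E\big[|Q_xD\varphi|^2\big]+\iint_{y,y'\le x}w(y)w(y')\norm{D_{\kappa_y}D_{\kappa_{y'}}\varphi}_2^2\,\dd y\,\dd y' .
\]
Taking first $x=\infty$ and then a general $x$, we deduce
\begin{gather}
\iint w(y)w(y')\norm{D_{\kappa_y}D_{\kappa_{y'}}\varphi}_2^2\,\dd y\,\dd y'\le\norm{N\varphi}_2^2,\label{eq:bochner}\\
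\norm{N_x\varphi}_2^2\le K\,\E[\Gamma(\varphi)]+\norm{N\varphi}_2^2 .\label{eq:partial}
\end{gather}

We define the corrector by
\[
a(x)=\int_{-\infty}^xw(y)\,D_{\kappa_y}\varphi\,\dd y .
\]
It vanishes for $|x|\ge3$, because $\int w(y)\kappa_y\,\dd y=0$, and $a^\sharp\in\cC$. We have $\xi(x)=W(\kappa_x)+W(\bar k)$ and $D_{m_x}a=D_{\kappa_x}\del_xa-\del_x(D_{\kappa_x}a)$. This gives
\[
La+w\otimes N\varphi=\del_xJ,
\]
where
\[
J=\e\,\del_xa-W(\bar k)\,a-D_{\kappa_x}a-N_x\varphi+\Big(\int_{-\infty}^xw\Big)N\varphi .
\]
The function $J$ also vanishes for $|x|\ge3$. We bound its terms.

First, $a(x)^2\le\Gamma(\varphi)$ and $\int(\del_xa)^2\,\dd x\le C\,\Gamma(\varphi)$. The term $W(\bar k)a$ is then bounded by \eqref{eq:weight}, and $N_x\varphi$ by \eqref{eq:partial}. For $x\le0$ we have $\int_{-\infty}^xw\le3w(x)$, so the Cauchy--Schwarz inequality gives
\[
(D_{\kappa_x}a(x))^2\le3w(x)\int w(y)\,(D_{\kappa_x}D_{\kappa_y}\varphi)^2\,\dd y .
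\]
The same holds for $x\ge0$, by writing $a(x)$ as minus the integral over $[x,\infty)$. Hence \eqref{eq:bochner} bounds the term $D_{\kappa_x}a$. Since $L$ commutes with $\sharp$ and $\e^{-1}\le K$, Lemma \ref{lem:three} now yields
\begin{equation}\label{eq:Nphi}
[(w\otimes N\varphi)^\sharp]_t\le K\sqrt t\,\Big(\norm{N\varphi}_2+\norm{\Gamma(\varphi)^{1/2}}_2+t^{-3}\norm{\Gamma(\varphi)^{1/2}}_4\Big).
\end{equation}
By density, \eqref{eq:Nphi} holds for every $\varphi$ with a finite chaos expansion.

To prove the lemma, we may assume that $g$ has a finite chaos expansion. Indeed, we can approximate $g$ in $L^4$ by polynomials and apply $1-\Pi_d$ to them. Let $\varphi=(N+1/t)^{-1}g$, so that $\norm{N\varphi}_2\le\norm g_2$. We have
\[
d=\int(\eta_{-1}-\eta)(y)\,\kappa_y\,\dd y,
\]
and $w\ge c$ on the support of $\eta_{-1}-\eta$. Hence $(D_d\varphi)^2\le C\,\Gamma(\varphi)$. Using $\Pi_dg=0$ and the Poincar\'e inequality along $d$, we get
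\[
\E[\Gamma(\varphi)]+\norm\varphi_2^2/t=\E[g(\varphi-\Pi_d\varphi)]\le C\norm g_2\,\E[\Gamma(\varphi)]^{1/2}.
\]
Thus $\E[\Gamma(\varphi)]\le C\norm g_2^2$ and $\norm\varphi_2\le C\sqrt t\,\norm g_2$.

It remains to bound $\Gamma(\varphi)$ in $L^2$. The Markov semigroup $P_s=e^{-sN}$ satisfies $DP_s=e^{-sQ}P_sD$, hence $\Gamma(P_sg)\le P_s\Gamma(g)$. The usual interpolation (see \cite[Section 4.7]{BGL}) gives
\[
P_s(g^2)\ge2\int_0^sP_r\Gamma(P_{s-r}g)\,\dd r\ge2s\,\Gamma(P_sg).
\]
Since $\varphi=\int_0^\infty e^{-s/t}P_sg\,\dd s$, we obtain $\norm{\Gamma(\varphi)^{1/2}}_4\le C\sqrt t\,\norm g_4$.

We now write $g=N\varphi+\varphi/t$. We apply \eqref{eq:Nphi} to the first term, and the first bound of Lemma \ref{lem:three} to the second.
\end{proof}

\subsection{Upper bound}\label{sec:upper}

\begin{proposition}\label{prop:upper}
For every $A$ there are constants $\ell_0$, $t_0$ and $C$ with the following property. If $t\ge t_0$, $\ell_0\le\ell\le(\log t)^3$ and $(\rho,\e)$ is $(A,\ell)$-normalized, then the solution of Equation \eqref{eq:system} satisfies
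\[
\norm{X_t-X_0}_2\le t^{2/3}(\log t)^C .
\]
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop:pullback} to $f=x+(\Theta\otimes\bar\chi)^\sharp$. Then $\del_xf=(\eta\otimes\bar q)^\sharp$. By Proposition \ref{prop:resolvent},
\[
\norm{f-x}\le Ct^{2/3},\qquad\norm{\del_xf}\le Kt^{1/6}.
\]
The martingale term therefore has norm at most $Kt^{2/3}$. By Lemma \ref{lem:three}, the same is true of $[\e\,\del_x^2f]_t$. We obtain
\begin{equation}\label{eq:reduction}
\norm{X_t-X_0}_2\le Kt^{2/3}+[\xi\,\del_xf]_t .
\end{equation}

The function $\xi\,\del_xf$ is the periodization of $\eta(x)\xi(x)\bar q$. By \eqref{eq:z}, the integral of the latter in $x$ is $z_0\bar q$. Hence
\[
\xi\,\del_xf=(w\otimes z_0\bar q)^\sharp+\del_xJ^\sharp,\qquad
J(x)=\bar q\int_{-\infty}^x\big(\eta(y)\xi(y)-w(y)z_0\big)\dd y .
\]
Here $J$ vanishes for $|x|\ge3$. Each $J(x)$ is the product of $\bar q$ and a centered Gaussian variable with variance at most $K$. So $\norm{J^\sharp}\le Kt^{1/6}$, and $[\del_xJ^\sharp]_t\le Kt^{2/3}$.

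It remains to bound the three terms given by Equation \eqref{eq:projected}.
\begin{itemize}
\item By Lemma \ref{lem:corrector}, $[(w\otimes g)^\sharp]_t\le Kt^{2/3}$.
\item We have $(w\otimes(h_1-h))^\sharp=\del_x(\tilde w\otimes h)^\sharp$, where $\tilde w(x)=\int_x^{x+1}w$. By Lemma \ref{lem:three}, this term contributes at most $K\sqrt t\,\norm h_2\le Kt^{2/3}$.
\item By Lemma \ref{lem:three} again, $[(w\otimes\chi/t)^\sharp]_t\le C\norm\chi_2\le Ct^{2/3}$.
\end{itemize}
We insert these bounds in \eqref{eq:reduction}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{sec:proof}

We return to Equation \eqref{eq:polymer} and put $\sigma(t)=\norm{X_t}_2$. Since $\rho$ is compactly supported, the data \eqref{eq:scaling} are $(A,\ell)$-normalized for a fixed $A$ and all large $\ell$. We fix one such $\ell\ge\ell_0$. Proposition \ref{prop:upper} then gives
\begin{equation}\label{eq:upper}
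\sigma(t)^2\le t^{4/3}(\log t)^C\qquad\text{for large }t .
\end{equation}
The rest of the proof uses only \eqref{eq:upper} and Assumptions \ref{ass}.

\medskip
We start with the second statement. Let $\phi(x)=R\,\phi^0(x/R)$, where $\phi^0\in C_c^\infty(\R)$ has derivative $1$ on $[-2,2]$. Writing $\xi_t(\phi)=\int\xi_t\phi$, we have
\begin{equation}\label{eq:mass}
\xi_0(\phi)-\xi_t(\phi)=\int_0^t(\phi'*b)(X_s)\,\dd s .
\end{equation}
Let $\beta=\int b>0$. For large $R$, we have $\phi'*b\ge\beta/2$ on $[-R,R]$ and $|\phi'*b|\le C$ everywhere. For $\delta>0$, let $\mathcal A$ be the event that $|X_t|\le R$ and that $X$ spends at most $\delta t$ outside $[-R,R]$ before time $t$. If $\delta$ is a sufficiently small constant, then \eqref{eq:mass} is at least $\beta t/4$ on $\mathcal A$.

The field $\tilde\xi=\xi_t(X_t+\cdot)$ has the law of $\xi$. On $\mathcal A$ we have
\[
|\xi_t(\phi)|\le\sup_{|y|\le R}|\tilde\xi(\phi(\cdot+y))| .
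\]
By the Sobolev inequality in $y$, the second moment of this supremum is at most $C(\norm\phi_2^2+R^2\norm{\phi'}_2^2)\le CR^3$. The same bound holds for $\xi_0(\phi)$. Therefore
\begin{equation}\label{eq:confined}
\PP(\mathcal A)\le CR^3/t^2 .
\end{equation}

Let $S(t)=\frac1t\int_0^t\sigma(s)^2\,\dd s$. The increments of $X$ are stationary, so $\sigma(t)\le\sigma(s)+\sigma(t-s)$. Averaging over $s$ gives $\sigma(t)^2\le4S(t)$. By Markov's inequality,
\[
1-\PP(\mathcal A)\le R^{-2}\big(\sigma(t)^2+S(t)/\delta\big)\le CR^{-2}S(t).
\]
We choose $R=ct^{2/3}$, with $c$ so small that $\PP(\mathcal A)\le\frac12$. This proves $S(t)\ge c't^{4/3}$.

\medskip
We turn to the lower bound in the first statement. Subadditivity gives $\sigma(s)\le(s/t)\sigma(t)+\sup_{r\le t}\sigma(r)$. For $k\ge1$, we deduce from \eqref{eq:upper} that
\[
c'(kt)^{4/3}\le S(kt)\le2k^2\sigma(t)^2+2t^{4/3}(\log t)^C .
\]
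Take $k=(\log t)^C$, with the same $C$. For large $t$, the last term is less than half of the left-hand side. Hence $\sigma(t)^2\ge\frac14c'k^{-2/3}t^{4/3}$.

\medskip
Finally, we prove the third statement. The event $\{\max_{s\le t}|X_s|\le R\}$ is contained in $\mathcal A$. We apply \eqref{eq:confined} with $t=2^n$ and $R=2t^{2/3}/\log t$. The resulting probabilities are $O(n^{-3})$, and the Borel--Cantelli lemma gives the lower bound.

For the upper bound, each $X_i$ with $i\le2^n$ an integer is a sum of dyadic increments, with at most one of each length $2^j$. There are $2^{n-j}$ increments of length $2^j$. Using \eqref{eq:crude} on the unit intervals, we get
\[
\Big\lVert\max_{s\le2^n}|X_s|\Big\rVert_2\le C2^{n/2}+\sum_{j=0}^n2^{(n-j)/2}\sigma(2^j)\le2^{2n/3}n^C
\]
for large $n$. We conclude by Markov's inequality and the Borel--Cantelli lemma.\qed

\section{Generalization}\label{sec:general}

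Proposition \ref{prop:upper} allows the range of the interaction to grow logarithmically with time. This lets us remove the condition on the support.

\begin{theorem}\label{th:general}
The conclusions of Theorem \ref{th:main} hold for every kernel which satisfies Assumptions \ref{ass}.
\end{theorem}

\begin{proof}
By Section \ref{sec:proof}, it is enough to prove \eqref{eq:upper}. Let $t$ be large and $\ell=(\log t)^2$. Let $\zeta$ be smooth, equal to $1$ near $0$ and supported in $[-\frac1{50},\frac1{50}]$. We set $\tilde\rho(x)=\rho(x)\zeta(x/\ell)$. By exponential decay, $\norm{\rho-\tilde\rho}_{H^1}\le t^{-50}$.

Let $\tilde b$ and $\tilde\xi$ be built from $\tilde\rho$ and the same white noise $W$. Let $\tilde\PP$ be the joint law of $W$ and the corresponding polymer up to time $t$. The rescaled data \eqref{eq:scaling} of $\tilde\rho$ are $(A,\ell)$-normalized, with $A$ independent of $t$. We apply Proposition \ref{prop:upper} at the time $t\ell^{-3/2}\int\tilde\rho$ and obtain
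\[
\tilde\E[X_t^2]\le t^{4/3}(\log t)^C .
\]

We now compare $\tilde\PP$ with the law $\PP$ of the original model. We have $\norm{b'-\tilde b'}_\infty\le Ct^{-50}$. By the Sobolev inequality on unit intervals, the variable
\[
M=\sup_x\frac{(\xi(x)-\tilde\xi(x))^2}{1+x^2}
\]
satisfies $\norm M_2\le Ct^{-100}$. By Girsanov's formula and \eqref{eq:crude}, the relative entropy of $\PP$ with respect to $\tilde\PP$ is at most
\[
\int_0^t\Big(\E\big[M(1+X_s^2)\big]+t^2\norm{b'-\tilde b'}_\infty^2\Big)\dd s\le Ct^{-97}.
\]
By Pinsker's inequality, the total variation distance between the two laws is at most $Ct^{-48}$. By \eqref{eq:crude}, the fourth moment of $X_t$ is at most $Ct^4$ under both laws. The Cauchy--Schwarz inequality gives $|\E[X_t^2]-\tilde\E[X_t^2]|\le Ct^{-22}$, and \eqref{eq:upper} follows.
\end{proof}

\end{document}
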